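\documentclass[12pt,a4paper,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\numberwithin{equation}{section}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}

\title{Shocks in place of rarefaction fans:\\ driven lattice systems that violate\\ the entropy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
A one-dimensional driven lattice system with one conserved quantity is expected to follow, on large scales, the entropy solution of the associated conservation law. We show that this is false, even for translation invariant, non-degenerate dynamics of finite range with product equilibria. We give an explicit system of nearest-neighbor interacting diffusions whose two-sided equilibrium initial condition remains a microscopically sharp shock for all times, although the entropy solution contains a rarefaction fan. The law of the system seen from the shock is computed exactly. A second system, with the same equilibria and the same flux, does converge to the entropy solution. Hence the flux and the equilibria do not determine the hydrodynamic limit.

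We also construct nearest-neighbor exclusion processes with Bernoulli equilibria which, from two-sided Bernoulli initial conditions, stay arbitrarily close to shocks forbidden by the entropy condition. These include shocks with outgoing characteristics on both sides.
\end{abstract}

\section{Introduction}
This paper is about stochastic dynamics on $\Z$ with one conserved quantity. The dynamics are translation invariant, non-degenerate and of finite range, and they have an invariant product measure for each density $\rho$. Let $j(\rho)$ be the mean current in that measure. We start from the \emph{two-sided} product measure, with density $\rho_-$ on the left of the origin and $\rho_+$ on the right, and ask what happens at large times.

The basic example is the totally asymmetric simple exclusion process (TASEP), for which $j(\rho)=\rho(1-\rho)$. It develops a shock if $\rho_-<\rho_+$ and a rarefaction fan if $\rho_->\rho_+$. Corwin, Ferrari and P\'ech\'e~\cite{CFP10} found the limit process of the fluctuations in each macroscopic region. The cube-root part of their picture is now described by the KPZ fixed point and the directed landscape~\cite{MQR21,DOV22}, also for partial asymmetry~\cite{ACH24}.

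This picture is believed to be universal. To apply it to another model one first solves
\begin{equation}\label{eqCL}
\partial_t\rho+\partial_x j(\rho)=0
\end{equation}
with the entropy condition. This locates the shocks, the fans and the characteristics, and one then attaches a limit process to each region. The first step is already a universality conjecture: \emph{the macroscopic profile is the entropy solution of} (\ref{eqCL}). In the physics literature it takes the form of an extremal current principle~\cite{PS99,HKPS01}. Three kinds of results support it.
\begin{itemize}
\item It holds for large classes of attractive systems, whether or not $j$ is concave~\cite{AV87,Rez91,BGRS02}.
\item Without attractiveness, the relative entropy method proves it for as long as the solution is smooth~\cite{Yau91,TV03}.
\item Compensated compactness proves it beyond shocks for models whose symmetric part is made to grow with the scaling parameter~\cite{FT04,FN06}.
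\end{itemize}
We show that for a fixed non-attractive dynamics the conjecture is false. There are three results.

\medskip\noindent
(a) For an explicit system of interacting diffusions the hydrodynamic limit from a two-sided measure exists and is a single shock, whereas the entropy solution has a fan (Theorem~\ref{ThmMain}). Characteristics enter this shock on one side and leave it on the other. The entropy solution also fails to be the limit for smooth initial profiles with the same values at infinity.

\medskip\noindent
(b) After a change in the reversible part of the dynamics, which affects neither the equilibria nor $j$, the limit is the entropy solution (Theorem~\ref{ThmTwin}). So no other selection rule in terms of the flux and the equilibria can be correct either.

\medskip\noindent
(c) The conjecture also fails for nearest-neighbor exclusion processes with Bernoulli equilibria, for any prescribed $0<\rho_-<\rho_+<1$ (Theorem~\ref{ThmExcl}).

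\medskip
We know of no earlier example of this kind. For partial differential equations the phenomenon is familiar. Regularizations of a non-convex conservation law that combine diffusion and dispersion produce \emph{undercompressive} shocks, as shown by Jacobs, McKinney and Shearer for the modified KdV--Burgers equation~\cite{JMS95}; see also~\cite{LeF02}. That equation suggested our first model. A stochastic system differs from the equation in one important respect. Every finite pattern appears near the shock again and again, including arbitrarily large pieces of the entropy solution. A stable traveling wave of an approximating equation therefore says nothing about large times.

\bigskip\noindent\textbf{Methods in the proofs}\\
Let $\mu_k$ be the two-sided product measure with its jump at $k$. The density of $\mu_k$ with respect to $\mu_0$ is an exponential of the height function at $k$, that is, the microscopic Cole--Hopf transform of G\"artner~\cite{Gar88}. For the partially asymmetric exclusion process and special densities, $\mu_k$ evolves into a mixture of its own translates. This is due to Belitsky and Sch\"utz~\cite{BS02}, and related product shock measures were found in~\cite{DLS97,Bal01}. All these shocks satisfy the entropy condition.

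We use two weaker properties, which leave room for non-convex fluxes. For the diffusions, the generator applied to $\mu_k$ is a discrete gradient in $k$ (Proposition~\ref{PropKey}). The law modulo translations is then stationary. This property survives the addition of an arbitrarily strong lattice modified KdV flow, which bends the flux across its chord. For the exclusion processes, the Belitsky--Sch\"utz identity is replaced by an inequality. We add fast jumps which change the flux at intermediate densities. Those that could harm the inequality are allowed only where the Cole--Hopf transform is exponentially smaller than at a nearby site.

Two questions remain open. For the exclusion processes we prove closeness to the forbidden shock, but not the existence of a hydrodynamic limit. For the diffusions we prove that the shock position fluctuates on a scale at most $t^{1/2}$, but we do not identify its limit process. The rule of~\cite{CFP10}, which projects fluctuations along the characteristics to time zero, does not apply to it, because the characteristics behind the shock do not come from time zero.

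\section{Results}
We begin with the diffusions and then turn to exclusion processes. The facts about entropy solutions that we use are collected in Section~\ref{subsectDef}.

\subsection{Interacting diffusions}\label{subsectDiff}
The state is a height function $h=(h(k))_{k\in\Z}\in\R^\Z$. The conserved variables are the increments $u_k=h(k)-h(k-1)$, and we set $a_k=\tanh(u_k/2)$. Fix $\alpha\in\R$. For $a,b\in[-1,1]$ define
\begin{equation}\label{eqCoeff}
\begin{aligned}
D(a,b)&=7+2(b-a),\\
B(a,b)&=7(b-a)+3a^2-4ab+3b^2-2,\\
J(a,b)&=6a^2+4ab+6b^2-4+\alpha(a+b).
\end{aligned}
\end{equation}
With independent standard Brownian motions $W_k$, the dynamics is
\begin{equation}\label{eqSDE}
dh_t(k)=(B-J)(a_k,a_{k+1})\,dt+\sqrt{2D(a_k,a_{k+1})}\,dW_k(t).
\end{equation}
As functions of $h$, the coefficients are smooth and bounded, with bounded derivatives, and $3\le D\le 11$. Picard iteration gives a unique strong solution from every initial configuration. The terms $D$ and $B$ form the reversible part of the dynamics, and $J$ is the drive. The term proportional to $\alpha$, taken alone, is the lattice modified KdV equation $\dot a_k=-\frac\alpha2(1-a_k^2)(a_{k+1}-a_{k-1})$.

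For $|\varphi|<1$ let $\nu_\varphi$ be the measure under which the $u_k$ are independent with law
\begin{equation}
\lambda_\varphi(du)=\frac{\sin\pi\varphi}{\pi\varphi}\,\frac{e^{\varphi u}}{4\cosh^2(u/2)}\,du .
\end{equation}
These measures are invariant (Lemma~\ref{LemEq}). The density and the flux are
\begin{equation}\label{eqFlux}
\rho=\nu_\varphi(u_0)=\frac1\varphi-\pi\cot\pi\varphi,\qquad j(\rho)=\nu_\varphi(J-B)=12\varphi^2+2\alpha\varphi .
\end{equation}
The map $\varphi\mapsto\rho$ is an increasing bijection from $(-1,1)$ to $\R$, and $j$ is smooth and Lipschitz.

Let $\mu_k$ be the product measure with $u_i\sim\lambda_{1/2}$ for $i\le k$ and $u_i\sim\lambda_{-1/2}$ for $i>k$. Its densities are $\rho_-=2$ and $\rho_+=-2$, and $j(\pm2)=3\pm\alpha$. The Rankine--Hugoniot speed of the jump is therefore $\alpha/2$. The characteristic speeds are
\begin{equation}\label{eqSpeeds}
j'(\pm2)=\frac{2\alpha\pm12}{\pi^2-4}.
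\end{equation}
Both are smaller than $\alpha/2$ as soon as
\begin{equation}
\alpha>\alpha_c:=\frac{24}{\pi^2-8}\approx12.84 .
\end{equation}
In this case the jump violates the entropy condition, and the entropy solution has a rarefaction fan starting at $x=j'(2)t$.

We normalize $h_0(0)=0$ and write $X_t$ for the position of the maximum of $h_t$. The notation $O_\Pb(\sqrt t)$ stands for a random variable whose ratio to $\sqrt t$ is tight as $t\to\infty$.

\begin{thm}\label{ThmMain}
Consider the dynamics (\ref{eqSDE}) with the coefficients (\ref{eqCoeff}).\\
(a) Let $\alpha\in\R$ and start from $\mu_0$. For every $t$, the maximizer $X_t$ exists and is unique almost surely, and the law of $(h_t(X_t+y)-h_t(X_t))_{y\in\Z}$ does not depend on $t$.\\
(b) In the same setting, $X_t=\alpha t/2+O_\Pb(\sqrt t)$, and for every $A>0$,
\begin{equation}\label{eqTent}
\max_{|x|\le At}\Big|\,h_t(x)+3t+2\big|x-\tfrac{\alpha}{2}t\big|\,\Big|=O_\Pb(\sqrt t).
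\end{equation}
Thus the hydrodynamic limit is a single shock from $2$ to $-2$. For $\alpha>\alpha_c$ it is not the entropy solution.\\
(c) Let $\alpha>\alpha_c$. Let $\rho_0$ be bounded and piecewise continuous, equal to $2$ near $-\infty$ and to $-2$ near $+\infty$. Start from independent $u_k$ with laws in the family $\lambda_\varphi$ and means $\rho_0(k/T)$. Then for every sufficiently large $\tau$, there is no sequence $T\to\infty$ along which $T^{-1}h_{\tau T}(\lfloor T\,\cdot\rfloor)$ converges, locally uniformly in probability, to the height function of the entropy solution at time $\tau$.
\end{thm}

\begin{remark}
The second law of thermodynamics holds. The entropy produced by the shock per unit time is the integral over $\varphi$ of the chord minus the flux,
\[
\int_{-1/2}^{1/2}\big(3+\tfrac\alpha2\rho-j\big)\,d\varphi=2>0 .
\]
For a strictly convex or concave flux, this one inequality implies the full entropy condition~\cite{Pan94,DOW04}. For a flux with an inflection point it does not, and Theorem~\ref{ThmMain} shows that the microscopic dynamics need not supply the other inequalities.
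\end{remark}

\subsection{A monotone dynamics with the same flux}
Keep $J$, and replace the reversible part by
\begin{equation}\label{eqCoeff2}
D(a,b)=D_0,\qquad B(a,b)=D_0(b-a),\qquad D_0=16+|\alpha| .
\end{equation}

\begin{thm}\label{ThmTwin}
With the coefficients (\ref{eqCoeff2}), the measures $\nu_\varphi$ are invariant and the flux is again (\ref{eqFlux}). From the initial law $\mu_0$,
\begin{equation}\label{eqHopf}
\frac1T h_{Tt}(\lfloor Tx\rfloor)\longrightarrow U(t,x):=\min_{|\rho|\le2}\big(\rho x-j(\rho)t\big)
\end{equation}
as $T\to\infty$, locally uniformly in probability. That is, the hydrodynamic limit is the entropy solution.
\end{thm}

For $\alpha>\alpha_c$ the two dynamics thus have the same equilibria, the same flux and the same initial law, but different hydrodynamic limits.

\subsection{Exclusion processes}
We now consider configurations $\eta\in\{0,1\}^\Z$, in which $\eta_k$ and $\eta_{k+1}$ are exchanged at a rate that depends on the surrounding sites. Call such a process \emph{regular} if its rates are translation invariant, of finite range and strictly positive, and if all Bernoulli product measures are invariant.

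Fix $0<\rho_-<\rho_+<1$. Define $q>1$, $m\in(\rho_-,\rho_+)$ and $v$ by
\begin{equation}\label{eqqm}
q=\frac{\rho_+(1-\rho_-)}{\rho_-(1-\rho_+)},\qquad q^m=\frac{1-\rho_-}{1-\rho_+},\qquad v=1-\rho_--\rho_+ .
\end{equation}
Let $\rho_{\rm sh}(\xi)$ equal $\rho_-$ for $\xi<v$ and $\rho_+$ for $\xi>v$.

\begin{thm}\label{ThmExcl}
Let $G\in C^\infty([0,1])$ vanish at $\rho_-$, at $\rho_+$ and in a neighborhood of $m$. Assume that $G\le0$ on $[0,m]$ and $G\ge0$ on $[m,1]$. For every $\e>0$ there is a regular exclusion process with the following properties.\\
(a) Its flux is within distance $\e$, in $C^1([0,1])$, of $\rho(1-\rho)(1+G'(\rho))$.\\
(b) From the two-sided Bernoulli measure with densities $\rho_\pm$, for all $\xi_1<\xi_2$,
\begin{equation}\label{eqExcl}
\limsup_{t\to\infty}\frac1t\log\Pb\bigg(\Big|\frac1t\sum_{\xi_1t<x\le \xi_2t}\eta_x(t)-\int_{\xi_1}^{\xi_2}\rho_{\rm sh}\Big|>\e\big(1+\sqrt{\xi_2-\xi_1}\big)\bigg)<0 .
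\end{equation}
\end{thm}

\begin{remark}
There is no restriction on the size of $G$. If $G$ is a large bump supported in $(m,\rho_+)$, the flux goes far below its chord between $\rho_-$ and $\rho_+$. If $G''(\rho_+)$ and $-G''(\rho_-)$ are large, then $j'(\rho_-)<v<j'(\rho_+)$, and characteristics leave the shock on both sides. In either case take $\xi_1=v$ and $\xi_2>\max|j'|+1$. By (\ref{eqQ}) below, the mass of the entropy solution in $[\xi_1,\xi_2]$ differs from that of $\rho_{\rm sh}$ by an amount bounded below as $\e\to0$. So for a fixed small $\e$ the process does not converge to the entropy solution for its own flux.
\end{remark}

\subsection{Entropy solutions: definitions}\label{subsectDef}
The entropy solution of (\ref{eqCL}) is $\partial_xV$, where $V$ is the viscosity solution of $\partial_tV+j(\partial_xV)=0$. We call $V$ its height function and normalize $V(0,0)=0$. We use the comparison principle in the following form~\cite{Bar94}. Let $j$ be Lipschitz, $V$ a Lipschitz solution, and $V_*$ a lower semicontinuous supersolution with $V_*-V$ bounded on bounded time intervals. If $V_*\ge V$ at time $0$, then $V_*\ge V$ at all times.

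Two-sided data are solved by Hopf's formula~\cite{BE84}. For $V(0,x)=-2|x|$ the solution is the function $U$ in (\ref{eqHopf}). It equals the single shock $-3t-2|x-\alpha t/2|$ if and only if $j$ lies below its chord on $[-2,2]$. This fails when $j'(2)<\alpha/2$. For $\rho_-<\rho_+$, the mass of the entropy solution in $[\xi_1,\xi_2]$ at time $1$ is
\begin{equation}\label{eqQ}
Q(\xi_1)-Q(\xi_2),\qquad Q(\xi)=\min_{\rho_-\le\rho\le\rho_+}\big(j(\rho)-\xi\rho\big).
\end{equation}

\section{Proof of results}
Constants $c,C>0$ may change from line to line. ``With high probability'' means with probability tending to one.

\subsection{The generator applied to product measures}\label{subsectGen}
Write $\partial_k=\partial/\partial h(k)$, and $D_k=D(a_k,a_{k+1})$, and similarly $B_k$ and $J_k$. The generator of (\ref{eqSDE}) is
\[
L=\sum_kL_k,\qquad L_k=D_k\partial_k^2+(B_k-J_k)\partial_k .
\]
A \emph{test function} is a smooth function of finitely many $u_i$ which is bounded together with all its derivatives. Define the signed measures
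\begin{equation}
\Phi_k=(1-a_k)(9a_k+\alpha)\,\mu_k .
\end{equation}
Their total variation is at most $2(9+|\alpha|)$.

\begin{prop}\label{PropKey}
Let $F$ be a test function.\\
(a) For both sets of coefficients, $\nu_\varphi(LF)=0$ and (\ref{eqFlux}) holds.\\
(b) For the coefficients (\ref{eqCoeff}), $\mu_k(LF)=\Phi_{k+1}(F)-\Phi_k(F)$.
\end{prop}

\begin{proof}
On functions of $(a,b)=(a_k,a_{k+1})$ the derivative $\partial_k$ acts as
\[
\partial=\tfrac12(1-a^2)\partial_a-\tfrac12(1-b^2)\partial_b .
\]
We need three polynomial identities. Since $\partial(b-a)=-\frac12(2-a^2-b^2)$, both sets of coefficients satisfy
\begin{equation}\label{eqId1}
\partial D+(b-a)D=B .
\end{equation}
Next,
\begin{align*}
\partial J&=6(b^3-a^3)+2ab(b-a)-4(b-a)+\tfrac\alpha2(b^2-a^2),\\
(b-a)J&=6(b^3-a^3)-2ab(b-a)-4(b-a)+\alpha(b^2-a^2).
\end{align*}
Adding these gives
\begin{equation}\label{eqId2}
\partial J+(b-a)J=\Gamma(b)-\Gamma(a),\qquad \Gamma(a)=12a^3-8a+\tfrac32\alpha a^2 .
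\end{equation}
Finally, for the coefficients (\ref{eqCoeff}),
\begin{equation}\label{eqId3}
\begin{aligned}
D+B+J&=1+9(a^2+b^2+b-a)+\alpha(a+b)\\
&=1+(1+b)(9b+\alpha)-(1-a)(9a+\alpha).
\end{aligned}
\end{equation}

We also need some moments. The logarithmic derivative of the density of $\lambda_\varphi$ is $\varphi-a$, so $\lambda_\varphi(f')=\lambda_\varphi((a-\varphi)f)$. Taking $f=1,a,a^2$ gives
\[
\lambda_\varphi(a)=\varphi,\qquad \lambda_\varphi(a^2)=\tfrac13(1+2\varphi^2),\qquad \lambda_\varphi(a^3)=\tfrac13(2\varphi+\varphi^3).
\]
Hence $\nu_\varphi(B)=0$ and $\nu_\varphi(J)=12\varphi^2+2\alpha\varphi$. The mean of $u$ is the logarithmic derivative of $\pi\varphi/\sin\pi\varphi$. This proves (\ref{eqFlux}). Moreover,
\begin{equation}\label{eqGamma}
\lambda_\varphi(\Gamma)=4\varphi^3+\alpha\varphi^2+\tfrac\alpha2 .
\end{equation}

Now let $\mu$ be a product measure with $u_i\sim\lambda_{\varphi_i}$. Let $p$ be the joint density of $(u_i,u_{i+1})$ and put $s_i=\varphi_i-\varphi_{i+1}$. Then $\partial_i\log p=a_{i+1}-a_i+s_i$. By (\ref{eqId1}), $\partial_i(pD_i)=p(B_i+s_iD_i)$. Together with (\ref{eqId2}) this gives
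\begin{align*}
\frac1p\Big[\partial_i^2(pD_i)-\partial_i\big(p(B_i-J_i)\big)\Big]&=\frac1p\,\partial_i\big(p(s_iD_i+J_i)\big)\\
&=\Gamma(a_{i+1})-\Gamma(a_i)+s_i(s_iD_i+B_i+J_i).
\end{align*}
Integrate by parts and sum over $|i|\le N$, where $N$ is so large that $F$ depends only on the $u_i$ with $|i|<N$. The terms with $\Gamma$ telescope, and the two that remain are independent of $F$. We get
\begin{equation}\label{eqMaster}
\mu(LF)=\big(\lambda_{\varphi_{N+1}}(\Gamma)-\lambda_{\varphi_{-N}}(\Gamma)\big)\mu(F)+\sum_{|i|\le N}s_i\,\mu\big((s_iD_i+B_i+J_i)F\big).
\end{equation}
For $\mu=\nu_\varphi$ the right side vanishes, which proves (a).

For $\mu=\mu_k$ and $N>|k|$ we have $s_i=\Id_{i=k}$. By (\ref{eqGamma}) the first term in (\ref{eqMaster}) is $-\mu_k(F)$, and this cancels the constant $1$ in (\ref{eqId3}). Thus
\[
\mu_k(LF)=\mu_k\big((1+a_{k+1})(9a_{k+1}+\alpha)F\big)-\Phi_k(F).
\]
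Since $d\mu_{k+1}/d\mu_k=e^{u_{k+1}}=(1+a_{k+1})/(1-a_{k+1})$, the first term is $\Phi_{k+1}(F)$.
\end{proof}

\subsection{Coupling lemmas}
The three lemmas of this section apply to both sets of coefficients, except where stated. The arguments in the first two are standard for infinite systems of diffusions; compare~\cite{HS81}.

Let $P_t$ be the semigroup of the increments. By the \emph{system in a box} we mean that the heights in a finite interval follow (\ref{eqSDE}) and the others are frozen. For the box $[-n,n]$, write $P^n_t$ for the semigroup and $L^n=\sum_{|k|\le n}L_k$ for the generator. Since the coefficients are bounded, the exponential martingale inequality gives
\begin{equation}\label{eqIncr}
\Pb\Big(\sup_{s\le t}|h_s(x)-h_0(x)|>Ct+r\Big)\le2e^{-cr^2/t}
\end{equation}
for every initial configuration.

\begin{lem}\label{LemSpeed}
There is a constant $K$ with the following property. Let $n\ge Kt$. Let $h,h'$ be driven by the same noise, each of them either the infinite system or a system in a box containing $I=[x-n,x+n]$.\\
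(a) If $h_0=h_0'$ on $I$, then $\E(h_t(x)-h_t'(x))^2\le Ce^{-n}$.\\
(b) For the coefficients (\ref{eqCoeff2}), if $h_0\le h'_0$ on $I$, then $h_s(x)\le h'_s(x)+Ce^{-n}$ for all $s\le t$.
\end{lem}

\begin{proof}
Put $\delta_k=h(k)-h'(k)$.

(a) Let $y_k(s)=\E\delta_k(s)^2$. For $k\in I$ we have $y_k(s)\le C(s+s^2)$. For $k$ in the interior of $I$, It\^o's formula gives $y_k(s)\le C\int_0^s\sum_{|i-k|\le1}y_i$. Iterating $n$ times, $y_x(t)\le C(t+t^2)(Ct)^n/n!$, which is at most $Ce^{-n}$ if $K$ is large.

(b) Here the noise cancels in $\delta_k$, so $|\dot\delta_k|\le C$. Since $|\partial_aJ|,|\partial_bJ|\le D_0$, the drift $D_0(b-a)-J$ is nondecreasing in $h(k\pm1)$ and nonincreasing in $h(k)$. Therefore $\dot\delta_k\le C(\delta_{k-1}^++\delta_{k+1}^+)$ whenever $\delta_k\ge0$. Apply the same iteration to $\delta_k^+$.
\end{proof}

\begin{lem}\label{LemCore}
Let $F$ be a test function and $t>0$. Then $P^n_sF$ is a test function, $P^n_tF\to P_tF$ pointwise, and $\sup_{s\le t}\|(L-L^n)P^n_sF\|_\infty\to0$ as $n\to\infty$.
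\end{lem}

\begin{proof}
The first claim is the smooth dependence of a finite system on its initial condition. The second follows from Lemma~\ref{LemSpeed}(a).

For large $n$ we have $(L-L^n)P^n_sF=(L_{-n-1}+L_{n+1})P^n_sF$. Let $\xi_k(s)$ and $\zeta_k(s)$ be the first and second derivatives of $h_s(k)$ with respect to $h_0(n+1)$. For $|k|\le n$ they vanish at time $0$. They solve linear stochastic equations with bounded nearest-neighbor coefficients, and the equation for $\zeta$ has a source that is quadratic in $\xi$. Hence $y_k=\E(\xi_k^4+\zeta_k^2)$ satisfies $\dot y_k\le C\sum_{|i-k|\le1}y_i$, with $y_{n+1}=1$ and $y_{-n-1}=0$. Gronwall's inequality gives $\sum_{|k|\le n+1}e^{n+1-k}y_k(s)\le e^{Cs}$. Since $F$ depends on a fixed finite set of sites, $\|L_{n+1}P^n_sF\|_\infty\le C(F,t)e^{-n/4}$. The other end is treated in the same way.
\end{proof}

\begin{lem}\label{LemEq}
The measures $\nu_\varphi$ are invariant. If the initial law is $\nu_\varphi$, with density $\rho$, then
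\begin{equation}\label{eqEq1}
\E\big(h_t(x)-\rho x+j(\rho)t\big)^2\le C(1+t+|x|),
\end{equation}
and for every $A>0$, in probability as $T\to\infty$,
\begin{equation}\label{eqEq2}
T^{-1}\sup_{t\le AT,\ |x|\le AT}|h_t(x)-\rho x+j(\rho)t|\to0 .
\end{equation}
\end{lem}

\begin{proof}
For a test function $F$,
\[
\nu_\varphi(P^n_tF)-\nu_\varphi(F)=\int_0^t\nu_\varphi(L^nP^n_sF)\,ds .
\]
This tends to zero by Proposition~\ref{PropKey}(a) and Lemma~\ref{LemCore}, which proves invariance.

Let $I_x=h_t(x)-h_0(x)$. Its mean is $-j(\rho)t$. We can write
\[
I_x-I_0=[h_t(x)-h_t(0)]-[h_0(x)-h_0(0)].
\]
By invariance each bracket is a sum of $|x|$ independent variables, so $\Var(I_x-I_0)\le C|x|$. Take $n=\lceil Kt\rceil$ and $x=2n+3$. By Lemma~\ref{LemSpeed}(a), $I_0$ and $I_x$ are within $L^2$ distance $C$ of the corresponding quantities for the boxes $[-n,n]$ and $[x-n,x+n]$. These two quantities are independent and have the same law. Hence $\Var I_0\le C(1+t)$, and (\ref{eqEq1}) follows.

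For (\ref{eqEq2}), fix $\e>0$. At the finitely many times in $\e T\Z\cap[0,AT]$, use (\ref{eqEq1}) at $x=0$ and the law of large numbers for the increments. Between these times, by (\ref{eqIncr}), no height with $|x|\le AT$ moves by more than $C\e T$, with high probability. Now let $\e\to0$.
\end{proof}

\subsection{Proof of Theorem~\ref{ThmMain}}

\subsubsection{Part (a)}
Let $F$ be a test function and $\Psi_N=\sum_{|k|\le N}\mu_k$. By Proposition~\ref{PropKey}(b) and Lemma~\ref{LemCore},
\[
\Psi_N(P^n_tF)-\Psi_N(F)=\int_0^t(\Phi_{N+1}-\Phi_{-N})(P^n_sF)\,ds+o(1)\qquad(n\to\infty).
\]
Therefore
\begin{equation}\label{eqTV}
|\Psi_N(P_tF)-\Psi_N(F)|\le4(9+|\alpha|)\,t\,\|F\|_\infty .
\end{equation}
Test functions determine the total variation norm of a finite signed measure. So (\ref{eqTV}) holds for all bounded measurable $F$.

Suppose now that $F$ is invariant under translations of the sequence $(u_i)$. Then so is $P_tF$. The $\mu_k$ are translates of $\mu_0$, so the left side of (\ref{eqTV}) equals $(2N+1)|\mu_0(P_tF)-\mu_0(F)|$. Letting $N\to\infty$ gives
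\begin{equation}
\mu_0(P_tF)=\mu_0(F).
\end{equation}
The event that $h$ has a unique maximizer is translation invariant. It has $\mu_0$-probability one, because the increments have densities and $h(x)\to-\infty$ as $|x|\to\infty$. Any function of the profile seen from the maximizer is translation invariant as well. This proves (a).

\subsubsection{Part (b)}
Define
\[
\Delta_t(n)=\max_{|y|\le n}\big|h_t(X_t+y)-h_t(X_t)+2|y|\big| .
\]
At time $0$ the profile consists of two independent random walks with drift $-2$ and exponential moments, and $X_0$ has exponential tails. Kolmogorov's inequality and Cram\'er's bound give
\begin{equation}\label{eqDelta}
\Delta_t(n)=O_\Pb(\sqrt n),\qquad \Pb(\Delta_t(n)>\e n)\le C(\e)e^{-c(\e)n}
\end{equation}
for $t=0$. By (a), these bounds hold uniformly in $t$.

We next bound $X_t$ roughly. With high probability $h_0(x)\le t-\frac32|x|$ for all $x$. Apply (\ref{eqIncr}) with $r=t+|x|/2$ and sum over $x$. With high probability, $h_t(x)\le Ct-|x|$ for all $x$, and $h_t(0)\ge-Ct$. So there is a constant $C_1$ such that, with high probability,
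\begin{equation}\label{eqRough}
|X_t|\le C_1t .
\end{equation}

Let $n=\lceil(K+C_1)t\rceil$ and $Y_t=h_t(X_t)$. We compute $h_t(\pm n)$ in two ways. By (\ref{eqDelta}) and (\ref{eqRough}),
\[
h_t(\pm n)=Y_t-2n\pm2X_t+O_\Pb(\sqrt t).
\]
On the other hand, $h_0$ agrees on $[0,\infty)$ with a profile of law $\nu_{-1/2}$, and on $(-\infty,0]$ with a profile of law $\nu_{1/2}$. By Lemma~\ref{LemSpeed}(a) and (\ref{eqEq1}),
\[
h_t(\pm n)=-2n-(3\mp\alpha)t+O_\Pb(\sqrt t).
\]
Comparing the two gives $X_t=\alpha t/2+O_\Pb(\sqrt t)$ and $Y_t=-3t+O_\Pb(\sqrt t)$. With (\ref{eqDelta}) this proves (\ref{eqTent}). The last assertion of (b) follows from (\ref{eqSpeeds}) and Section~\ref{subsectDef}.

\subsubsection{Part (c)}
Put $C_2=C_1+\sup|j'|+1$. The function $U(1,\cdot)$ is concave, and it has slope $\pm2$ outside $[-\sup|j'|,\sup|j'|]$. Since $\alpha>\alpha_c$, it is not of the form $c-2|x-x_0|$. By continuity and compactness,
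\[
\theta:=\min_{|x_0|\le C_1}\ \max_{|y|\le C_2}\big|U(1,x_0+y)-U(1,x_0)+2|y|\big|>0 .
\]
Let $t=\tau T$ and $n=\lceil C_2t\rceil$. The initial law differs from $\mu_0$ at $O(T)$ sites, with parameters $\varphi$ in a compact subset of $(-1,1)$. Hence, for some $p>1$, its density with respect to $\mu_0$ has $L^p(\mu_0)$ norm at most $e^{CT}$. By H\"older's inequality and (\ref{eqDelta}),
\begin{equation}\label{eqHolder}
\Pb\big(\Delta_t(n)>\theta t/2\big)\le Ce^{CT-c\tau T},
\end{equation}
with constants that do not depend on $\tau$. This tends to zero if $\tau$ is large. For large $\tau$ the proof of (\ref{eqRough}) also applies to the present initial law.

Let $V$ be the height function of the entropy solution with data $\rho_0$. By the comparison principle, $|V(\tau,x)-\tau U(1,x/\tau)|\le M$ for a constant $M$ that depends only on $\rho_0$. Suppose that the rescaled heights converge to $V(\tau,\cdot)$ along some sequence $T\to\infty$. Then (\ref{eqRough}) and the definition of $\theta$ give $\Delta_t(n)\ge(\theta\tau-2M-1)T$ with high probability. For large $\tau$ this contradicts (\ref{eqHolder}). \qed

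\subsection{Proof of Theorem~\ref{ThmTwin}}
The invariance and the flux were obtained in Proposition~\ref{PropKey}(a) and Lemma~\ref{LemEq}. For the convergence we follow the argument of Barles and Souganidis for monotone schemes~\cite{BaS91}. Write $H_T(t,x)=T^{-1}h_{Tt}(\lfloor Tx\rfloor)$.

\emph{Upper bound.} Let $|\rho|\le2$ and $\e>0$. Take an equilibrium profile of density $\rho$ and raise it by $\e T$. With high probability it lies above $h_0$ on any given interval $[-AT,AT]$. By Lemma~\ref{LemSpeed}(b) and (\ref{eqEq2}), $H_T(t,x)\le\rho x-j(\rho)t+2\e$ on any given compact set, with high probability. Using finitely many values of $\rho$ we get $H_T\le U+3\e$ there.

\emph{Lower bound.} Let $U_*(t,x)$ be the supremum of the numbers $r$ such that, on some neighborhood of $(t,x)$ in $[0,\infty)\times\R$, $H_T\ge r$ with high probability. This function is lower semicontinuous, and (\ref{eqIncr}) gives $|U_*(t,x)+2|x||\le Ct$. By compactness, a continuous function that is strictly below $U_*$ on a compact set is below $H_T$ there with high probability. So it suffices to prove $U_*\ge U$. By the comparison principle, it is enough to check that $U_*$ is a supersolution.

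Let $\psi$ be smooth, with $\psi\le U_*$ near a point $(t,x)$, $t>0$, and with equality at that point. Put $\rho=\partial_x\psi(t,x)$. For small $\delta>0$,
\[
U_*(t-\delta,y)>\psi(t-\delta,x)+\rho(y-x)-C\delta^2\qquad\text{for }|y-x|\le3K\delta .
\]
Hence $H_T(t-\delta,\cdot)$ is above this line on the same interval, with high probability. At time $T(t-\delta)$ start an equilibrium process of density $\rho$, with independent initial increments and the same driving noise. Place it so that its rescaled profile converges to the same line lowered by $\delta^2$. Lemma~\ref{LemSpeed}(b) and (\ref{eqEq2}) give
\[
\psi(t,x)=U_*(t,x)\ge\psi(t-\delta,x)-j(\rho)\delta-(C+1)\delta^2 .
\]
Dividing by $\delta$ and letting $\delta\to0$ yields $\partial_t\psi+j(\partial_x\psi)\ge0$ at $(t,x)$. \qed

\subsection{Proof of Theorem~\ref{ThmExcl}}
In this section $\mu_k$ is the Bernoulli product measure with density $\rho_-$ on the sites $x\le k$ and $\rho_+$ on the sites $x>k$. Put $Z_k=d\mu_k/d\mu_0$. By (\ref{eqqm}),
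\begin{equation}\label{eqZ}
Z_k/Z_{k-1}=q^{\,m-\eta_k}.
\end{equation}

\subsubsection{The rates}
Write $G=G^+-G^-$ for the positive and negative parts, both of which are smooth. Choose $\kappa>0$ such that $G=0$ on $[m-2\kappa,m+2\kappa]$, and an integer $M\ge2/\kappa$. Let $R$ be a large integer and $n=(2M+1)R$.

Split a word $w\in\{0,1\}^n$ into a left, a central and a right block, of lengths $MR$, $R$ and $MR$. Let $\bar w_l,\bar w_c,\bar w_r$ be their densities, and set
\begin{equation}\label{eqg}
g(w)=\Id_{\{\bar w_l\ge m+\kappa\}}\,G^+(\bar w_c)-\Id_{\{\bar w_r\le m-\kappa\}}\,G^-(\bar w_c).
\end{equation}
For a longer finite word $w$, let $\mathcal G(w)$ be the sum of $g$ over its subwords of $n$ consecutive letters. With $w'=\eta_{k-n}\cdots\eta_{k-1}$ and $w''=\eta_{k+2}\cdots\eta_{k+n+1}$, define
\begin{equation}
c_k(\eta)=\mathcal G(w'\,1\,w'')-\mathcal G(w'\,0\,w'').
\end{equation}
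Thus the two sites $k,k+1$ are merged into one letter, and $c_k$ does not depend on $\eta_k,\eta_{k+1}$. Let $c_k^\pm$ be its positive and negative parts. The rates across the bond $(k,k+1)$ are
\begin{equation}\label{eqRates}
10\to01:\quad\frac q{q-1}+c_k^+,\qquad\qquad 01\to10:\quad\frac1{q-1}+c_k^- .
\end{equation}
They are translation invariant, of finite range and strictly positive. We need two properties of $c_k$.

\begin{lem}\label{LemRates}
Let $G_R(\rho)$ be the mean of $g$ under the Bernoulli measure of density $\rho$.\\
(a) There is a local function $\gamma_k$, the translate by $k$ of $\gamma_0$, with mean $G_R(\rho)$, such that $(\eta_{k+1}-\eta_k)c_k=\gamma_{k+1}-\gamma_k$. The mean of $c_k$ is $G_R'(\rho)$, and $G_R\to G$ in $C^2([0,1])$ as $R\to\infty$.\\
(b) For every configuration,
\begin{equation}\label{eqGate}
c_k^-Z_k\le2\|G'\|_\infty\,q^{-R}\sum_{|l|\le n}Z_{k+l}.
\end{equation}
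\end{lem}

\begin{proof}
(a) Let $\gamma_k$ be the decrease of $\mathcal G(\eta_{-N}\cdots\eta_N)$ when the letter $\eta_k$ is deleted. It does not depend on $N$ for large $N$. The deletion lowers the number of subwords by one, so the mean of $\gamma_k$ is $G_R(\rho)$. Deleting $\eta_k$ leaves the letter $\eta_{k+1}$ at the merged site, and deleting $\eta_{k+1}$ leaves $\eta_k$ there. This gives the identity. The mean of $c_k$ is $G_R'(\rho)$ by Russo's formula.

By independence of the three blocks,
\[
G_R(\rho)=p_l(\rho)\,(\mathcal B_RG^+)(\rho)-p_r(\rho)\,(\mathcal B_RG^-)(\rho).
\]
Here $\mathcal B_R$ is the Bernstein operator, and $p_l,p_r$ are the probabilities of the two events in (\ref{eqg}). We have $\mathcal B_RG^\pm\to G^\pm$ in $C^2$. For $\rho\ge m+3\kappa/2$, Hoeffding's inequality shows that $1-p_l$ and its first two derivatives are exponentially small in $R$. For $\rho\le m+3\kappa/2$ the same is true of $\mathcal B_RG^+$, while $p_l$ has $C^2$ norm $O(R^2)$. So $p_l\,\mathcal B_RG^+\to G^+$ in $C^2$. The other term is symmetric.

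(b) The first term of (\ref{eqg}) is nondecreasing in the letters of the left block. The second, with its minus sign, is nondecreasing in the letters of the right block. So a subword can contribute negatively to $c_k$ only if the merged site lies in its central block and one of its two indicators equals one. There are at most $R$ such subwords, and each contributes at most $2\|G'\|_\infty/R$ in absolute value. Thus $c_k^-\le2\|G'\|_\infty$.

Suppose that $c_k^->0$, and take such a subword. Assume first that its left block has density at least $m+\kappa$. By (\ref{eqZ}), $Z$ is multiplied by at most $q^{-\kappa MR}\le q^{-2R}$ across that block, and by at most $q^{R}$ from the end of the block to $k$. So $Z_k\le q^{-R}Z_x$, where $x$ is the site just before the block. Assume instead that the right block has density at most $m-\kappa$. Then $Z$ is multiplied by at least $q^{-R}$ from $k$ to the start of that block, and by at least $q^{2R}$ across it. So $Z_k\le q^{-R}Z_x$, where $x$ is the last site of the block. In both cases $|x-k|\le n$.
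\end{proof}

\subsubsection{Domination by a moving shock}
Let $L$ and $P_t$ now be the generator and the semigroup of the exclusion process. Let $r_x(\eta)$ be the rate (\ref{eqRates}) at the bond $(x,x+1)$, set to zero if $\eta_x=\eta_{x+1}$. Let $\eta^x$ be the configuration after the exchange. By Lemma~\ref{LemRates}(a),
\begin{equation}\label{eqGrad}
r_x(\eta^x)-r_x(\eta)=(1+c_x)(\eta_{x+1}-\eta_x)=(\eta_{x+1}+\gamma_{x+1})-(\eta_x+\gamma_x).
\end{equation}
For a local function $F$ and a product measure $\mu$, a change of variables gives, for large $N$,
\[
\mu(LF)=\sum_{|x|\le N}\mu\Big(\Big[r_x(\eta^x)\frac{\mu(\eta^x)}{\mu(\eta)}-r_x(\eta)\Big]F\Big).
\]
If $\mu$ has constant density, the sum telescopes by (\ref{eqGrad}). The two remaining terms are independent of $F$ and have equal means. So the Bernoulli measures are invariant and the process is regular. Its flux is $\rho(1-\rho)(1+G_R'(\rho))$, which proves part (a) of the theorem for large $R$.

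For $\mu=\mu_k$, the ratio $\mu(\eta^x)/\mu(\eta)$ differs from one only at $x=k$. There it equals $q$ if $\eta_k\eta_{k+1}$ is the word $10$, and $q^{-1}$ if it is $01$. Hence $\mu_k(LF)=\mu_k(f_kF)$, where
\begin{align*}
f_k={}&\rho_+-\rho_-+G_R(\rho_+)-G_R(\rho_-)\\
&+\eta_k(1-\eta_{k+1})\big(1+(q-1)c_k^-\big)-(1-\eta_k)\eta_{k+1}\big(1+(1-q^{-1})c_k^+\big).
\end{align*}
Local functions form a core~\cite{Lig85}, so this identity holds for all $F$ in the domain of $L$. Dropping the term with $c_k^+$ gives
\[
f_k\le(\eta_k-\rho_-)+(\rho_+-\eta_{k+1})+G_R(\rho_+)-G_R(\rho_-)+(q-1)c_k^- .
\]
Put $\beta_\pm=\rho_\pm(1-\rho_\pm)/(\rho_+-\rho_-)$. Checking the two values of $\eta_k$ and of $\eta_{k+1}$, one finds the identities behind the result of~\cite{BS02}:
\[
(\eta_k-\rho_-)Z_k=\beta_-(Z_{k-1}-Z_k),\qquad(\rho_+-\eta_{k+1})Z_k=\beta_+(Z_{k+1}-Z_k).
\]
Together with (\ref{eqGate}) they give, for $F\ge0$ in the domain of $L$,
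\begin{equation}\label{eqSuper}
\mu_k(LF)\le\sum_l b_l\big(\mu_{k+l}(F)-\mu_k(F)\big)+\delta_R\,\mu_k(F).
\end{equation}
Here, with $\e_R=2(q-1)\|G'\|_\infty q^{-R}$,
\[
b_l=\beta_+\Id_{l=1}+\beta_-\Id_{l=-1}+\e_R\Id_{|l|\le n},\qquad\delta_R=G_R(\rho_+)-G_R(\rho_-)+(2n+1)\e_R .
\]
Since $G(\rho_\pm)=0$, we have $\delta_R\to0$ as $R\to\infty$.

Let $S_t$ be the random walk from $0$ that jumps by $l$ at rate $b_l$. For a local function $F\ge0$, apply (\ref{eqSuper}) to $P_sF$. It shows that
\[
s\mapsto e^{-\delta_Rs}\sum_k\Pb(S_{t-s}=k)\,\mu_k(P_sF)
\]
is nonincreasing on $[0,t]$. Therefore
\begin{equation}\label{eqDom}
\mu_0(P_tF)\le e^{\delta_Rt}\sum_k\Pb(S_t=k)\,\mu_k(F).
\end{equation}

We finish with two large deviation bounds. For $|\theta|$ small, $\sum_lb_l(e^{\theta l}-1)$ converges as $R\to\infty$ to $\beta_+(e^\theta-1)+\beta_-(e^{-\theta}-1)$, because $n=(2M+1)R$ and $\e_R\le Cq^{-R}$. Moreover $\beta_+-\beta_-=v$. So there is $c(\e)>0$ such that, for all large $R$ and all $t$,
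\[
\Pb(|S_t-vt|>\e t/2)\le2e^{-c(\e)t}.
\]
If $|k-vt|\le\e t/2$, Hoeffding's inequality shows that the event in (\ref{eqExcl}) has $\mu_k$-probability at most $2e^{-\e^2t}$ for large $t$. By (\ref{eqDom}), the left side of (\ref{eqExcl}) is at most $\delta_R-\min(c(\e),\e^2)$. This is negative for large $R$, for all $\xi_1<\xi_2$. \qed

\end{document}
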